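\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Multiplicative Weights Update in Every Potential Game:\\ Convergence to Local Maxima Almost Always}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Randomly initialized first order methods avoid saddle points that have a direction of positive curvature. Panageas, Piliouras and Wang proved this for Multiplicative Weights Update (MWU) on a product of simplices. Such results say nothing about degenerate saddles. We show that MWU avoids \emph{all} saddle points, of any order, whenever the objective is analytic and convex in each player's own variables. This covers the potential of every finite potential game, with no genericity assumption. For small fixed stepsizes and almost every initial condition, MWU converges to a true local maximum, and it does so at a linear rate. In a game without ties the limit is a strict pure Nash equilibrium. The proof combines a volume argument with a new theorem on gradient dynamics: up to errors smaller than every power of the distance to the limit, a trajectory cannot oscillate across any hypersurface.
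\end{abstract}

\section{Introduction}

With random initialization, gradient ascent avoids every saddle point at which the Hessian has a positive eigenvalue \cite{Lee}. Panageas, Piliouras and Wang \cite{PPW} carried this result over to the constrained problem
\begin{equation}\label{eq:problem}
\max_{x\in D}P(x),\qquad D=\Big\{(x_{ij}) : x_{ij}\ge0,\ \sum\nolimits_{j}x_{ij}=1\text{ for }1\le i\le N\Big\}.
\end{equation}
Write $\pi_{ij}=\partial P/\partial x_{ij}$ for the payoff of strategy $j$ of player $i$. Multiplicative Weights Update (MWU) with stepsizes $\epsilon_i>0$ is the dynamics
\begin{equation}\label{eq:mwu}
x_{ij}^{t+1}=\frac{x_{ij}^t\,w_{ij}(x^t)}{\sum_k x_{ik}^t\,w_{ik}(x^t)},\qquad w_{ij}=1+\epsilon_i\pi_{ij}\quad\text{or}\quad w_{ij}=e^{\epsilon_i\pi_{ij}}.
\end{equation}
For the first rule, \cite{PPW} shows that almost no initial condition converges to a point violating the second order KKT conditions.

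One would like the limit to be a local maximum, and second order conditions do not give this. If $P=\prod_{i}(x_{i1}-\frac12)$ with $N\ge3$, the center of $D$ is a saddle with zero Hessian. A saddle can also hide behind a constraint that is active with zero multiplier, and such points can attract projected gradient methods with positive probability \cite{NLR}. Known methods for escaping degenerate saddles use higher derivatives \cite{AG}. For general $P$, MWU does get stuck: with one player, two strategies and $P=(x_1-\frac12)^3$, every interior start with $x_1<\frac12$ converges to the saddle.

The main application of MWU is to potential games, where $P$ is multilinear. Kleinberg, Piliouras and Tardos \cite{KPT} proved convergence to weakly stable equilibria, a second order notion, and showed that these are pure in \emph{generic} congestion games. For two players, distinct payoffs suffice \cite{MPP}. Best response dynamics converges exponentially fast to pure equilibria, again in generic games \cite{SMK}. Without genericity, it is known that only strict equilibria are asymptotically stable for the continuous time dynamics \cite{Flokas}. This does not prevent other equilibria from attracting a set of positive measure, and some of them do. We determine which ones can.

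\paragraph{Statement of our results}
Let $e_{ij}=\pi_{ij}-\sum_kx_{ik}\pi_{ik}$ be the excess payoff.

\begin{definition}[Block-convex function]
$P$ is block-convex if, for each $i$, it is convex in $x_i$ on the simplex when the other players' strategies are fixed. Multilinear functions are block-convex.
\end{definition}

\begin{definition}[Regular local maximum]
A point $x^*\in D$ is a regular local maximum if $P$ is constant on the smallest face of $D$ containing $x^*$, and $e_{ij}(x^*)<0$ whenever $x^*_{ij}=0$.
\end{definition}

Such a point is a local maximum in the usual sense. Indeed, let $x$ be near $x^*$, and obtain $\hat x$ from $x$ by deleting the coordinates that vanish at $x^*$ and renormalizing. Then $P(\hat x)=P(x^*)$ and $P(x)-P(\hat x)=\sum_{x^*_{ij}=0}x_{ij}(e_{ij}(x^*)+o(1))\le0$.

\begin{theorem}[Avoid all saddles]\label{thm:main}
Let $P$ be analytic in a neighborhood of $D$ and block-convex. There is $\epsilon_0>0$ such that the following holds for either rule in \eqref{eq:mwu} and all stepsizes $\epsilon_i\in(0,\epsilon_0)$. For Lebesgue almost every $x^0\in D$, the orbit converges to a regular local maximum $x^*$, and $|x^t-x^*|=O(e^{-ct})$ for some $c=c(x^0)>0$.
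\end{theorem}

\begin{corollary}\label{cor:games}
In any finite potential game, let the players run the exponential rule with small enough fixed stepsizes, from a random profile whose law is absolutely continuous. With probability one, play converges exponentially fast to a Nash equilibrium that is a local maximum of the potential. All pure profiles in its support have the same potential, and every unused strategy is strictly worse. If no player is indifferent between two strategies against a pure profile of the others, the limit is a strict pure equilibrium.
\end{corollary}

\begin{remark}
Critical points need not be isolated and may be degenerate to any order. The cubic example shows that block-convexity cannot be dropped. Convergence of the iterates to some point is not new. It follows from the \L ojasiewicz inequality \cite{AMA}; see \cite{CFS} for general Bregman methods. The content of the theorem is the nature of the limit and the rate.
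\end{remark}

\paragraph{Our techniques}
For multilinear $P$, the continuous time version of MWU preserves volume in logarithmic coordinates \cite{EA,Flokas}. This suggests that a set of positive measure cannot converge to a degenerate point. There are two obstacles. First, the discrete dynamics can contract volume \cite{CP}. Second, the total volume is infinite. A strategy that is almost a best response can become exponentially rare, absorb volume, and come back later. If this could go on forever, volume would give no information.

We exclude this with Theorem \ref{thm:osc}, which says that approximate gradient trajectories do not oscillate, up to errors smaller than all powers. Whether exact analytic gradient trajectories can oscillate is the finiteness conjecture of Moussu and Kurdyka. It is a strengthening of Thom's gradient conjecture, which was proved in \cite{KMP}. We know only of partial results on it, in low dimension \cite{Sanz}. Our argument also proves it for polynomials (Remark \ref{rem:exact}). We borrow the curve of minimal gradient from \cite{Kurdyka}, the idea of a bounded control function from \cite{KMP}, and the type of estimates used in regular stratifications \cite{KP,Verdier}.

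Given non-oscillation, every quantity along a slowly converging orbit behaves like a power of $t$. If the Hessian decays more slowly than $1/t$, it produces an expansion that beats the loss of volume. Otherwise the exponentially rare strategies decouple, and the volume argument applies to the remaining ones.

\paragraph{Notation}
$C$ and $c$ denote positive constants, and $a\asymp b$ means $a=O(b)$ and $b=O(a)$. Players may have different numbers of strategies. Section \ref{sec:osc} is independent of MWU and has its own notation. The standard facts that we use are stated in the appendices.

\section{Non-oscillation of Gradient Trajectories}\label{sec:osc}

Given a curve $\gamma(t)\to0$, call a function of $t$ \emph{flat} if it is $O(|\gamma(t)|^N)$ for every $N$. Write $d_Z(t)=\dist(\gamma(t),Z)$. All statements concern large $t$.

\begin{theorem}\label{thm:osc}
Let $f$ be a smooth function and $A$ a smooth matrix function near $0\in\R^n$, with $A(0)=I$. Let $\gamma:[0,\infty)\to\R^n\setminus\{0\}$ be locally Lipschitz and tend to $0$. Assume that, outside a null set of times, $|\gamma'|\ge|\gamma|^C$ and $\nabla f(\gamma)-A(\gamma)\gamma'$ is flat. Then for every smooth function $q$, either $q(\gamma)$ is flat, or $|q(\gamma)|\ge|\gamma|^N$ for some $N$ and all large $t$.
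\end{theorem}

\subsection{Induction on the dimension}

Call a closed semialgebraic set $Z$ \emph{good} if $d_Z\ge|\gamma|^N$ for some $N$, and every closed semialgebraic $S$ satisfies $d_S=o(d_Z)$ or $d_Z=O(d_S)$.

\begin{proposition}\label{prop:step}
Let $Y=\{0\}$ and $k=0$, or let $Y$ be the closure of the graph of a smooth semialgebraic map with bounded derivative on an open subset of $\R^k$, where $1\le k<n$. In the second case, assume $d_Z>0$ and $d_Y=o(d_Z)$ for every closed semialgebraic $Z$ of dimension less than $k$. Then $d_Y$ is flat or $Y$ is good.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:osc} from Proposition \ref{prop:step}]
Let $H_k$ be the following statement: for each closed semialgebraic $Z$ of dimension at most $k$, there is a good $Z'$ of dimension at most $k$ with $d_{Z'}=O(d_Z)$. The proposition with $Y=\{0\}$ gives $H_0$.

Assume $H_{k-1}$. A closed set of dimension $k$ is a finite union of a set of lower dimension and of sets $Y$ as in the proposition, up to permutations of coordinates. For each $Y$, either $d_{Z'}=O(d_Y)$ for some good $Z'$ of lower dimension, or the proposition applies. Distances to two good sets are always comparable in one direction. So either $H_k$ holds, or $d_Y$ is flat for some $Y$ of dimension $k$.

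In the latter case let $S$ be closed and semialgebraic, and let $Y'$ be the closure of $Y\setminus S$. Then $\dim(S\cap Y')<k$. By $H_{k-1}$ and the \L ojasiewicz inequality, $d_S+d_{Y'}\ge|\gamma|^N$ for some $N$, while $\min(d_S,d_{Y'})\le d_Y$ is flat. By continuity, $d_S$ is flat or bounded below by a power of $|\gamma|$. If this case never occurs, then $H_{n-1}$ holds and gives the lower bound whenever $\dim S<n$. Taking $S=\{q=0\}$ and using the \L ojasiewicz inequality again proves the theorem for polynomials $q$.

Finally let $q$ be smooth with $|q(\gamma)|\ge|\gamma|^N$ at arbitrarily large times, and let $q_1$ be its Taylor polynomial of degree $N$. The polynomial $4q_1^2-|x|^{2N}$ exceeds $|\gamma|^{2N}$ at arbitrarily large times. Hence it is eventually positive along $\gamma$, and $|q(\gamma)|\ge|\gamma|^{N+1}$.
\end{proof}

The rest of the section proves the proposition. Put $r=d_Y$ and assume that $r$ is not flat.

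\subsection{Scales and gauges}

Let $y(u)$ be the point of the graph above $u\in\R^k$, and let $u_0(t)$ consist of the first $k$ coordinates of $\gamma(t)$. For every closed nowhere dense semialgebraic $Z\subset\R^k$,
\begin{equation}\label{eq:generic}
\dist(u_0,Z)>0\qquad\text{and}\qquad r=o(\dist(u_0,Z)).
\end{equation}
To see this, add to $Z$ the boundary of the domain of $y$. The part of $Y$ above $Z$ has dimension less than $k$. Since the slope is bounded, it lies within $O(r+\dist(u_0,Z))$ of $\gamma$.

So $u_0(t)$ is eventually inside or outside each semialgebraic set. The semialgebraic functions of $u$, identified when they agree along the tail of $u_0$, therefore form an ordered field $K$. Call a positive $a\in K$ an \emph{upper scale} if $r=o(a(u_0))$, and a \emph{lower scale} otherwise. Both classes are closed under multiplication by positive constants, and each lower scale is $o(\cdot)$ of each upper scale. The function $|y|$ is an upper scale. As $r$ is not flat, $|y|^{N_0}$ is a lower scale for some integer $N_0$. A \emph{range} is a set
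\[
\{b=(u,\rho): u\in U,\ a_1(u)<\rho<a_2(u)\},
\]
where $U$ is an open semialgebraic set containing the tail of $u_0$, $a_1$ is a lower scale and $a_2$ is an upper scale. If $k=0$, we put $y=0$ and $N_0=1$, and the ranges are the intervals $0<\rho<a_2$.

By cell decomposition, every semialgebraic set contains a range or misses one. The semialgebraic functions of $b$, identified when they agree on a range, form an ordered field $K'$. Each of them is smooth and of constant sign on some range. \emph{Estimates involving $b$ refer to ranges.} Thus $\psi=O(1)$ means that $\psi$ is bounded on some range, and $\psi=o(1)$ means that for each $\varepsilon>0$ we have $|\psi|<\varepsilon$ on some range. A bounded element of $K'$ is a real constant plus $o(1)$.

\begin{lemma}\label{lem:scales}
\begin{enumerate}
\item[(a)] If $m\in K$, then $|\nabla m|=O(|m|/\dist(u,Z))$ for some $Z$ as in \eqref{eq:generic}.
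\item[(b)] If $m\in K'$, then $\rho|\nabla m|=O(|m|)$. If $\psi\in K'$ is bounded, then $\rho|\nabla\psi|=o(1)$.
\item[(c)] Let $k\ge1$. For each $d$ there is a lower scale $a_d\ge|y|^{N_0}$ with the following property. If a set defined by polynomials of degree at most $d$ contains a range, then it contains one with $a_1=Ca_d$ for some constant $C$.
\item[(d)] There are positive $\phi_1,\dots,\phi_l\in K$ such that each positive $a\in K$ satisfies $a\asymp\prod\phi_i^{\theta_i}$ for some $\theta\in\mathbb Q^l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be a nonzero polynomial in $u$. Let $Z$ contain the zeros of all its nonzero derivatives, of every order including $0$, and put $\delta=\dist(u,Z)$. Rescale the ball $B(u,\delta)$ to the unit ball and normalize the coefficients of $q$. The normalized polynomials of this degree none of whose derivatives changes sign on the unit ball form a compact set. None of them vanishes at the center, since otherwise, by induction, all its derivatives would. Hence $q$ has small relative variation on the complex ball of radius $c\delta$.

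A polynomial $\sum q_i(u)\rho^i$ has one dominant term as soon as $\rho$ differs by a large constant factor from each nonzero ratio $|q_i/q_j|^{1/(j-i)}$. This holds on a range. There the polynomial has small relative variation on the complex ball of radius $c\rho$.

A nonzero $m$ satisfies an irreducible equation $\sum A_im^i=0$ with polynomial coefficients. Apply the above to the $A_i$ and to the discriminant. Then $m$ extends holomorphically to the complex ball, of radius $c\delta$ in (a) and $c\rho$ in (b). At each point of the ball two terms of the equation have comparable size. So $|m|$ is within a constant factor of one of the finitely many central values $|A_i/A_j|^{1/(j-i)}$. By connectedness, $|m|$ varies by a bounded factor, and Cauchy's estimate gives the gradient bounds. For bounded $\psi$, apply the bound to $\psi$ minus its limit.

For (c), elements of $K$ with different orders of magnitude are linearly independent over $\R$. So polynomials in $u$ of degree at most $d$ have only finitely many orders of magnitude, and so do the ratios above. Take for $a_d$ the largest of $|y|^{N_0}$ and of representatives of the lower ones. For (d), elements with multiplicatively independent orders of magnitude are algebraically independent, and $K$ has transcendence degree $k$ over $\R$.
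\end{proof}

A \emph{gauge} is a seminorm $\|e\|=\sum_i|d\psi_i(e)|$ on tangent vectors at $b$, given by finitely many bounded $\psi_i\in K'$. We say that it \emph{contains} the $\psi_i$. By (b), every gauge satisfies
\begin{equation}\label{eq:gauge}
\|e\|=o(|e|/\rho).
\end{equation}

\begin{lemma}[Lifting]\label{lem:lift}
Let $S$ be a semialgebraic set of pairs $(b,w)$ with $w$ bounded. There are a gauge and a range over which every curve $(b(t),w(t))$ has the following property. At almost every time at which it is differentiable and lies in $S$, there is a vector $\bar w$ with $|\bar w|\le\|b'\|$ such that $w'-\bar w$ is the velocity at $w$ of a $C^1$ curve in the fiber $S_b$.
\end{lemma}

\begin{proof}
Over a range, split $S$ into finitely many $C^1$ cells, each projecting submersively onto the range. For almost every such $t$, the curve is tangent to the cell that contains it. Fix a cell. For a point $s$ of it, let $L_se$ be the shortest vector such that $(e,L_se)$ is tangent to the cell. The map $L_s$ is linear. We take $\bar w=L_sb'$ and have to bound it.

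A semialgebraic section $b\mapsto(b,s(b))$ of the cell satisfies $|L_{s(b)}e|\le|ds(e)|=o(|e|/\rho)$. By semialgebraic choice, $\|L_s\|\le1/\rho$ on all fibers over some range. For each $b$, choose points $s_1(b),\dots,s_q(b)$ such that the $L_{s_i}$ form a basis of the span of all the $L_s$, with volume at least half of the supremum. This choice can be made semialgebraically. By Cramer's rule, each $L_s$ is a combination of the $L_{s_i}$ with coefficients at most $2$ in absolute value. So $|L_se|\le2\sum_i|ds_i(e)|$, which is bounded by a gauge.
\end{proof}

\subsection{Coordinates adapted to a scale}

Replace $f$ and $A$ by Taylor polynomials of high degree, so that $|\nabla f(\gamma)-A(\gamma)\gamma'|\le|\gamma|^{N_0}|\gamma'|$. Put $g_x(v,w)=A(x)v\cdot w$. Fix a lower scale and a closed one-form
\[
a=C_0\prod\phi_i^{\theta_i}\ge|y|^{N_0},\qquad p=d\log a=\sum\theta_i\,d\log\phi_i .
\]
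The constants $\theta$ and $C_0$ will be chosen at the end. If $k=0$, put $a=0$ and $p=0$.

We identify a vector in $\R^k$ with the tangent vector of $Y$ above it. Let $E(u)$ be a semialgebraic linear isometry from $\R^{n-k}$ onto the space of vectors $\xi$ with $g_y(e,\xi)=0$ for all tangent $e$. Let $p^\sharp$ be the tangent vector with $g_y(e,p^\sharp)=p(e)$ for all tangent $e$. For $\nu\in\R^{n-k}$ define
\[
\xi(u,\nu)=s\,E\nu-\tfrac12|\nu|^2p^\sharp ,
\]
where $s$ is the root near $1$ of $s^2-s\,E\nu\cdot p^\sharp+\frac14|\nu|^2|p^\sharp|^2=1$. The fibers are bent in this way so that
\begin{equation}\label{eq:identities}
|\xi|=|\nu|,\qquad g_y(e,\xi)=-\tfrac12|\nu|^2p(e)\quad\text{for tangent }e.
\end{equation}
By Lemma \ref{lem:scales}(a), the quantities $\rho|p^\sharp|$, $\rho^2|Dp^\sharp|$, $\rho|DE|$ and $\rho|D^2y|$ are $o(1)$. So $d\xi=E\,d\nu+o(1)$ for $|\nu|=O(\rho)$. By \eqref{eq:generic} and the inverse function theorem,
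\[
\gamma(t)=y(u(t))+\xi(u(t),\nu(t))
\]
with $u,\nu$ locally Lipschitz, $|u-u_0|=O(r)$ and $|\nu|\asymp r$. Nonzero elements of $K$ have asymptotically equal values at $u$ and at $u_0$. Now set
\[
\rho=\max(|\nu|,a(u)),\qquad z=\nu/\rho,\qquad b=(u,\rho),\qquad \ell=\rho'/\rho,\qquad\tau=\ell-p(u').
\]
At almost every time, \emph{either $|z|=1$ and $z\cdot z'=0$, or $|z|<1$ and $\tau=0$}.

We will use finitely many estimates, each valid on some range. Until Step 5 below, we assume that $b(t)$ eventually lies in a range on which all of them hold. For $|z|\le1$ put
\[
F(b,z)=f\big(y(u)+\xi(u,\rho z)\big).
\]
The symbol $\nabla F$ denotes the gradient in $z$, \emph{taken along the unit sphere when $|z|=1$}. Let $\omega=\|b'\|$, for a gauge containing $u$, $\rho$, $\rho^{1/N_0}$ and the entries of $E$ and $\rho p^\sharp$.

\begin{lemma}\label{lem:motion}
There is a bounded semialgebraic linear map $\Gamma(b)$ such that, at almost every time,
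\begin{align}
\nabla F&=\rho^2\big(z'+o(|z'|)+O(\omega)\big),\label{eq:fiber}\\
b'&=\Gamma(\partial_bF)+O\big(\rho(|z'|+\omega)\big).\label{eq:base}
\end{align}
\end{lemma}

\begin{proof}
Write $\approx$ for equality up to $O(\rho\omega)+o(\rho|z'|)$, and write $g=g_y$. The vector $\xi/\rho$ is a smooth function of $(z,E,\rho p^\sharp)$ with bounded derivatives, so $\xi'\approx\ell\xi+\rho Ez'$. Since $\rho\ge|y|^{N_0}$ and the gauge contains $\rho^{1/N_0}$, we have $|y||\ell|=O(\omega)$. Hence $|y||\xi'|\approx0$. As $g$ differs from the Euclidean product by $O(|y|)$, the two may be interchanged in any pairing with $\xi'$. Also $\rho|\gamma'|\approx0$.

Let $W=(e,\dot\nu)$ be a unit vector in the coordinates $(u,\nu)$, and let $\dot\xi=d\xi(W)$. The equation for $\gamma$ gives
\[
df(W)\approx g(u',e)+g(u',\dot\xi)+g(\xi',e)+g(\xi',\dot\xi).
\]
The second identity in \eqref{eq:identities} is an identity of one-forms. Take its exterior derivative, using $dp=0$, and evaluate on $(u',\nu')$ and $W$. This gives
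\[
g(u',\dot\xi)=g(e,\xi')+(\nu\cdot\nu')\,p(e)-(\nu\cdot\dot\nu)\,p(u')+O(\rho|u'|).
\]
By \eqref{eq:identities} and $\nu'=\ell\nu+\rho z'$,
\[
g(\xi',e)\approx g(e,\xi')\approx-\tfrac12\ell|\nu|^2p(e),\qquad
(\nu\cdot\nu')p(e)\approx\ell|\nu|^2p(e),\qquad
g(\xi',\dot\xi)\approx\ell\,\nu\cdot\dot\nu+\rho z'\cdot\dot\nu .
\]
The terms containing $p(e)$ cancel, and we are left with
\[
df(W)\approx g(u',e)+(\tau\nu+\rho z')\cdot\dot\nu .
\]
The term $\tau\nu$ is either zero or normal to the sphere, so \eqref{eq:fiber} follows. In both cases we also get $\partial_uF\approx g(u',\cdot)$ and $\partial_\rho F=\rho\tau+O(\rho(|z'|+\omega))$. Solving for $u'$ and for $\rho'=\rho\,p(u')+\rho\tau$ gives \eqref{eq:base}.
\end{proof}

Apply Lemma \ref{lem:lift} to the graph of a bounded semialgebraic function $G(b,z)$, separately over $|z|<1$ and $|z|=1$. For a suitable gauge we get, at almost every time at which $G$ is $C^1$ near the current point,
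\begin{equation}\label{eq:chain}
G'=\nabla G\cdot(z'-\bar z)+O(\|b'\|),\qquad|\bar z|\le\|b'\|.
\end{equation}

\subsection{Proof of Proposition \ref{prop:step}}

We show that $z(t)$ has finite length.

\paragraph{Step 1: critical levels.}
For each value $s$ of $F(b,\cdot)$, choose semialgebraically a point $z_*(b,s)$ minimizing $|\nabla F|$ on $\{F=s\}$. Cut the interval of values at $c_1<\dots<c_J$ in $K'$, including its endpoints, so that the following hold between consecutive cuts. The map $z_*$ is smooth. It stays in the open ball or stays on the sphere. Its coordinates and its speed $|\partial_sz_*|_1$ are monotone in $s$. Then
\[
\varphi(b,s)=\int_{c_1}^s|\partial_sz_*|_1\,ds
\]
is bounded, continuous and semialgebraic. Differentiating $F(b,z_*)=s$ gives the first inequality below. The second follows from it, because monotonicity gives $\varphi_s\min_j|s-c_j|\le\sup\varphi$:
\begin{equation}\label{eq:talweg}
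\varphi_s(b,F)\,|\nabla F|\ge1\ \text{ if }F\notin\{c_j\},\qquad\min_j|F-c_j|\le C_1|\nabla F|.
\end{equation}

We claim that $|\partial_bF-dc_j|=O(|\nabla F|/\rho)$ on the set where $|F-c_j|\le2C_1|\nabla F|$. By semialgebraic choice, it suffices to check this along each semialgebraic section $z(b)$ of that set. Put $m(b)=F(b,z(b))-c_j(b)$. Then $\partial_bF-dc_j=dm-\nabla F\cdot dz$, and Lemma \ref{lem:scales}(b) bounds both terms. With $V_j=\Gamma(dc_j)$, Lemma \ref{lem:motion} now gives
\begin{equation}\label{eq:sheet}
b'=V_j+O\big(\rho(|z'|+\omega)\big)\qquad\text{whenever }|F-c_j|\le2C_1|\nabla F|.
\end{equation}
Put $\Lambda_j=(F-c_j)/(c_{j+1}-c_j)$. Enlarge the gauge so that \eqref{eq:chain} holds for $G=\varphi(b,F)$, and for each $\Lambda_j$ on the set $\frac13\le\Lambda_j\le\frac23$. This gauge and $\omega=\|b'\|$ are fixed from now on.

\paragraph{Step 2: $b$ eventually follows one vector field.}
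Call the gap $c_{j+1}-c_j$ \emph{wide} if $\rho^2\|V_j\|=o(c_{j+1}-c_j)$. Otherwise it is $O(\rho^2\|V_j\|)$, and we call it \emph{narrow}.

Suppose that the gap is wide and $\frac13\le\Lambda_j\le\frac23$. By \eqref{eq:talweg} and \eqref{eq:fiber}, we have $|\nabla\Lambda_j|\ge c$ and $|z'|+\omega\ge c\,(c_{j+1}-c_j)/\rho^2$. By \eqref{eq:sheet} and \eqref{eq:gauge}, $\omega\le\|V_j\|+o(|z'|+\omega)$. Hence $\omega=o(|z'|)$, and \eqref{eq:chain} and \eqref{eq:fiber} give $\Lambda_j'>0$. So the midpoint of a wide gap can be crossed only upward. Eventually, therefore, a level $c_j$ nearest to $F$ can be chosen in one fixed block of levels joined by narrow gaps.

Across a narrow gap, Lemma \ref{lem:scales}(b) gives $|V_{j+1}-V_j|=O((c_{j+1}-c_j)/\rho)=O(\rho\|V_j\|)$. By \eqref{eq:gauge}, the numbers $\|V_j\|$ in a block are asymptotically equal. Let $V$ be one of the fields of our block and put $\beta=\|V\|\in K'$. From \eqref{eq:sheet} and \eqref{eq:gauge} we obtain, at almost all large times,
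\begin{equation}\label{eq:onefield}
b'=V+O\big(\rho(|z'|+\beta)\big),\qquad\omega=\beta+o(|z'|+\beta).
\end{equation}

\paragraph{Step 3: a control function.}
The function $\varphi(b,F)$ increases while $z$ moves fast, but it may drop steeply while $z$ moves slowly. We therefore cap its slope. Put
\[
\kappa=\min\Big(\varphi_s,\ \frac1{\rho^2\beta}\Big),\qquad\Phi(b,s)=\int_{c_1}^s\kappa\,ds,
\]
with $1/0=\infty$. The function $\Phi$ is bounded and continuous. It is semialgebraic, because the minimum switches only finitely many times. Both $\varphi$ and $\Phi$ are smooth off finitely many graphs $s=d(b)$ with $d\in K'$, which we take to include the $c_j$. Write $\Phi=\chi(b,\varphi)$, so that $0<\chi_\varphi\le1$ off these graphs.

Take a second gauge that contains the first one and the functions $\Phi(b,d(b))$. Take it large enough for Lemma \ref{lem:lift} to apply to the graph of $\chi$ and to the sets $\{F=d\}$, again separately over $|z|<1$ and $|z|=1$. Let $\omega_2$ be its value at $b'$. We claim that $\Phi(t)=\Phi(b,F)$ satisfies, almost everywhere where it is differentiable,
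\begin{equation}\label{eq:control}
|z'|\le2\Phi'+O(\beta+\omega_2).
\end{equation}

At almost all times with $F=d(b)$, Lemma \ref{lem:lift} gives $\nabla F\cdot(z'-\bar z)=0$ with $|\bar z|\le\omega_2$. Then $|z'|=O(\omega_2)$ by \eqref{eq:fiber}, and also $|\Phi'|\le\omega_2$. At the other times, apply \eqref{eq:chain} to $\chi$ with the second gauge and to $G=\varphi(b,F)$ with the first. This gives
\[
\Phi'=\chi_\varphi G'+O(\omega_2)=\kappa\,\nabla F\cdot(z'-\bar z)+O(\omega_2),\qquad|\bar z|\le\omega.
\]
Fix a large constant $C_2$. If $|z'|>C_2\beta$, then $\omega$ is a small fraction of $|z'|$ by \eqref{eq:onefield}. So \eqref{eq:fiber} gives $\nabla F\cdot(z'-\bar z)\ge\frac12|\nabla F||z'|$ and $|\nabla F|\ge\rho^2\beta$. With \eqref{eq:talweg} we get $\kappa|\nabla F|\ge1$, and \eqref{eq:control} follows. If $|z'|\le C_2\beta$, then $\omega=O(\beta)$ and $\kappa|\nabla F|=O(1)$. So $\Phi'=O(\beta+\omega_2)$, and \eqref{eq:control} follows again.

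The function $\Phi(t)$ is continuous. It is locally Lipschitz on the open set of times at which $F$ avoids the values $d(b)$. Elsewhere it equals one of the locally Lipschitz functions $\Phi(b,d(b))$. So it maps null sets to null sets. By \eqref{eq:control} its derivative is locally bounded below, so it is locally absolutely continuous (Appendix \ref{app:facts}). As $\beta\le2\omega+o(|z'|)$, integration over any late bounded interval gives
\begin{equation}\label{eq:lengthz}
\int|z'|\,dt\le C+C\int\omega_2\,dt .
\end{equation}

\paragraph{Step 4: the error is integrable.}
Let $\psi$ be one of the functions in the second gauge. By \eqref{eq:onefield} and \eqref{eq:gauge}, $\psi'=d\psi(V)+o(|z'|+\omega_2)$. The element $d\psi(V)$ of $K'$ has constant sign. Hence, for a fixed choice of sign, $|\psi'|\le\pm\psi'+o(|z'|+\omega_2)$. Since $\psi$ is bounded, summing and integrating gives
\[
\int\omega_2\,dt\le C+o(1)\int(|z'|+\omega_2)\,dt .
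\]
Together with \eqref{eq:lengthz}, this shows that $\int^\infty(|z'|+\omega_2)\,dt<\infty$.

In particular $z$ converges. Its limit is nonzero, because $|z|=\min(1,|\nu|/a)$ and $a$ is a lower scale (for $k=0$ we have $|z|=1$). So $r\asymp\rho$, and $r$ is bounded below by a power of $|\gamma|$.

Now let $S$ be closed and semialgebraic. The function $\Xi(b,z)=\min(1,\dist(y+\xi,S)/\rho)$ is bounded and uniformly Lipschitz in $z$. We may take the second gauge large enough for Lemma \ref{lem:lift} to apply to its graph. Then $|\Xi'|=O(|z'|+\omega_2)$. So $\min(1,d_S/\rho)$ converges, which is the dichotomy required for $Y$ to be good.

\paragraph{Step 5: choice of the scale.}
It remains to justify, for the given $S$, the assumption that $b(t)$ lies in a suitable range. For $k=0$ this is clear, so let $k\ge1$.

The functions and inequalities used above do not involve $C_0$. They involve $\theta$ only through $p$, where $\theta$ appears as a vector of real coefficients. Carrying out Step 3 for every block, we obtain all of them by a bounded number of quantifier eliminations, cell decompositions and semialgebraic choices. The thresholds for the $O(\cdot)$ and $o(\cdot)$ terms are again real coefficients. So the set of $b$ at which everything holds is defined by polynomials of degree at most some $d$ that does not depend on $\theta$.

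By Lemma \ref{lem:scales}(d), choose $\theta$ with $\prod\phi_i^{\theta_i}\asymp a_d$. By Lemma \ref{lem:scales}(c), that set contains a range with $a_1=Ca_d$. Now choose $C_0$ so large that $a>\max(a_1,|y|^{N_0})$. Then $\rho(t)\ge a>a_1$. Also $\rho(t)=o(a_2)$, since both $r$ and $a$ are $o(a_2)$. So $b(t)$ lies in the range for all large $t$. \qed

\begin{remark}\label{rem:exact}
If $f$ is a polynomial and $\gamma'=\nabla f(\gamma)$ exactly, then $\gamma$ is eventually inside or eventually outside each closed semialgebraic set. This is not needed below. To prove it, replace ``flat'' by ``eventually zero'' and ``$\ge|\gamma|^N$'' by ``$>0$''. Since $A=I$, the errors containing $|y|$ in Lemma \ref{lem:motion} vanish, so no lower bound on $\rho$ is needed.

The only new case is that $k\ge1$ and there is no lower scale. We then take $a=0$, $p=0$ and ranges $0<\rho<a_2$, and must check that $r$ is eventually zero or eventually positive. Let $n(u)$ be the normal component of $\nabla f(y(u))$. If $n$ vanishes along the tail, then the graph is locally invariant, and the claim follows from uniqueness for differential equations. Otherwise $(\xi\cdot n/|n|)'=|n|+O(r+r|D(n/|n|)|)>0$, because $r$ is $o(\cdot)$ of every positive element of $K$. So $\xi$ vanishes at most once.
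\end{remark}

\section{Convergence Analysis of MWU for Block-convex Functions}

We index all $n$ coordinates by a single letter $j$. Sums over $k$ run over the strategies of the same player as $j$. Let $T$ be the update rule and put $q_j=w_j/\sum_kx_kw_k$.

\subsection{Equations of the Jacobian}

We use two coordinate systems. The vector $y=\sqrt x$ lies on a product $\cS$ of unit spheres, and $T$ extends to the analytic map $y_j\mapsto y_jq_j^{1/2}$ of $\cS$. The gradient of $P$ on $\cS$ is $2v$, where $v_j=y_je_j$. The logarithmic coordinates are the numbers $\log(x_j/x_k)$, with one reference strategy $k$ for each player. Let $\mu$ be Lebesgue measure in these coordinates. It is a constant multiple of $\prod_jy_j^{-1}$ times the volume on $\cS$.

Let $B$ be the block diagonal matrix with blocks $\diag(y_i)(I-y_iy_i^\top)$, and put
\[
H=B^\top\nabla^2P\,B,\qquad\lambda=\|H\|_F .
\]
Let $\cE$ be the diagonal matrix that equals $\eta_i$ on block $i$. Here $\eta_i=\epsilon_i/(1+\epsilon_i\sum_kx_k\pi_k)$ for the linear rule, and $\eta_i=\epsilon_i$ for the exponential rule.

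\begin{lemma}\label{lem:jac}
If the stepsizes are small enough, the following hold on $D$ and on each of its faces.
\begin{enumerate}
\item[(a)] $P(Tx)-P(x)\ge c|v|^2$, and $Ty-y=A_0(y)v$ with $A_0$ analytic. At a KKT point, $A_0$ acts as $\cE/2$ on tangent vectors supported on the best responses.
\item[(b)] $T$ is a local diffeomorphism of $\cS$, with $DT=\diag(q^{1/2})+\cE H+O(|v|)$ on tangent vectors. The eigenvalues of $\cE H$ lie in $[-\frac12,\frac12]$, and the largest is at least $c\lambda$.
\item[(c)] $T$ is injective on the interior. Its Jacobian with respect to $\mu$ is at least $e^{-C(\lambda^2+|v|)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $q_j-1=\sum_kx_ka_{jk}(\pi_j-\pi_k)$, where $a_{jk}=a_{kj}=\epsilon_i(1+O(\epsilon_i))$ is analytic. At a KKT point, $a_{jk}=\eta_i$ for best responses $j,k$. The identity $y_jx_k(\pi_j-\pi_k)=x_kv_j-y_jy_kv_k$ gives the statements about $A_0$. The first order gain of player $i$ is $\frac12\sum_{j,k}x_jx_ka_{jk}(\pi_j-\pi_k)^2\ge\frac12\epsilon_i|v_i|^2$. The Taylor remainder is $O(\sum_i\epsilon_i^2|v_i|^2)$. This proves (a).

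For (b), $T$ is $C^1$-close to the identity. A tangent vector $\dot y$ changes $x$ by $2B\dot y$ and $\pi$ by $\dot\pi=2\nabla^2P\,B\dot y$. Let $W=\diag(d\log w_j/d\pi_j)$, so that $W_{jj}=\eta_i+O(|e_j|)$. Since $y_j(q_j-1)=O(|v|)$, differentiating $y_jq_j^{1/2}$ gives
\[
q_j^{1/2}\dot y_j+\tfrac12\eta_iy_j\Big(\dot\pi_j-\sum_kx_k\dot\pi_k\Big)+O(|v||\dot y|),
\]
which is the stated formula. The matrix $\cE H$ is similar to the symmetric matrix $\cE^{1/2}H\cE^{1/2}$. By block-convexity the diagonal blocks of $H$ are positive semidefinite, so the trace is nonnegative. Hence the largest eigenvalue is at least $c\lambda$. (This use of the trace goes back to \cite{KPT}.)

For (c), in logarithmic coordinates $T$ is the identity plus a map with uniformly small derivative, so it is injective. Its Jacobian is
\[
\det(I+W\nabla^2P\,BB^\top)=\det(I+B^\top W\nabla^2P\,B)=\det(I+\cE H+O(|v|)).
\]
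The logarithm of this is $\operatorname{tr}\cE H+O(\lambda^2+|v|)$, and the trace is nonnegative.
\end{proof}

From now on $x^0$ is interior. The next two lemmas are standard \cite{AMA,Lee,PPW}.

\begin{lemma}\label{lem:conv}
The orbit converges to a KKT point $x^*$, and $\sum_t|v^t|<\infty$. For some $\alpha>0$ we have $|y^t-y^*|=O(t^{-\alpha})$ and $|y^t-y^*|=O(|v^t|^\alpha)$.
\end{lemma}

\begin{proof}
Let $g_t=\lim_sP(x^s)-P(x^t)$. The \L ojasiewicz gradient inequality on $\cS$ gives $g_t^\vartheta\le C|v^t|$ for large $t$, with $\frac12<\vartheta<1$. By Lemma \ref{lem:jac}(a), $g_t^{1-\vartheta}-g_{t+1}^{1-\vartheta}\ge c|v^t|$ and $g_t-g_{t+1}\ge cg_t^{2\vartheta}$. So $\sum_{s\ge t}|v^s|=O(g_t^{1-\vartheta})$ and $g_t=O(t^{-1/(2\vartheta-1)})$. This gives convergence, the estimates, and $v(x^*)=0$. If $e_j(x^*)>0$, then $q_j(x^*)>1$ and $x_j^t$ grows exponentially, which is impossible.
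\end{proof}

\begin{lemma}\label{lem:strict}
For almost every $x^0$, the limit satisfies $H(x^*)=0$.
\end{lemma}

\begin{proof}
The matrix $H(x^*)$ is supported on the coordinates with $x_j^*>0$, where $q_j=1$. If it is nonzero, then $DT(y^*)$ has an eigenvalue greater than $1$ by Lemma \ref{lem:jac}(b). Cover all such fixed points by countably many of the neighborhoods given by Theorem \ref{thm:manifold}. An orbit converging to one of these points eventually stays in one neighborhood, so it enters one of countably many null sets. Preimages of null sets under the local diffeomorphism $T$ are null.
\end{proof}

\subsection{Slow orbits}

Call an orbit \emph{slow} if $H(x^*)=0$ and the convergence is not exponentially fast. Call a sequence \emph{negligible} if it is $O(t^{-K})$ for every $K$. Let $\Delta$ denote the forward difference in $t$.

\begin{lemma}\label{lem:tame}
Along a slow orbit, $|v^t|\ge t^{-K}$ for some $K$ and all large $t$. For each smooth function $h$ on $\cS$, the sequence $h_t=h(y^t)$ is either negligible, or it eventually has constant sign and $t\,\Delta h_t/h_t\to-\beta$ for some $\beta\in[0,\infty)$. In the second case $|h_t|=t^{-\beta+o(1)}$. In both cases $\Delta^kh_t=O(t^{-k})$ for each $k$.
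\end{lemma}

\begin{proof}
The coordinates with $e_j(x^*)<0$ decay exponentially. Setting them to zero defines an invariant submanifold of $\cS$. Take an analytic chart $\zeta$ on it, centered at $y^*$ and isometric at that point. Let $\zeta^t$ be the projection of the orbit. Then $\zeta^{t+1}=T(\zeta^t)+O(e^{-ct})$, and $T(\zeta)=\zeta+O(|\zeta|^2)$ by Lemma \ref{lem:jac}(b).

Since the orbit is slow, $|\zeta^t|\ge e^{-ct/4}$ for some arbitrarily large $t$. From such a time on, induction shows that this bound persists and that $|\zeta^{t+1}|\ge|\zeta^t|-C|\zeta^t|^2$. Hence $c/t\le|\zeta^t|\le Ct^{-\alpha}$. Lemma \ref{lem:conv} then gives $|v^t|\ge t^{-K}$.

Let $f$ be $P$ in the chart. By Lemma \ref{lem:jac}(a), $T(\zeta)-\zeta=A_1(\zeta)\nabla f(\zeta)$ with $A_1$ analytic and $A_1(0)$ symmetric positive definite. After a linear change of coordinates, $A_1(0)=I$. Write $\Delta\phi=\phi\circ T-\phi$ for functions $\phi$. As a formal series, $T$ is the time-one map of the vector field
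\[
\sum_{k\ge1}\frac{(-1)^{k+1}}k\,\Delta^k(\mathrm{id}).
\]
We have $\Delta^{k}(\mathrm{id})=O(|\zeta|^{k+1})$. By the mean value formula, $\Delta^k(\mathrm{id})$ is therefore $T-\mathrm{id}$ multiplied by an analytic matrix of order $O(|\zeta|^{k-1})$. By Borel's lemma, there is a smooth matrix $A_2$ with $A_2(0)=I$ such that the time-one map of $X=A_2\nabla f$ agrees with $T$ to infinite order.

Let $X_s$ be the flow of $X$, and interpolate the orbit by
\[
\gamma(t+s)=X_s(\zeta^t)+s\big(\zeta^{t+1}-X_1(\zeta^t)\big),\qquad0\le s\le1 .
\]
Then $\gamma'-X(\gamma)$ is negligible, $|\gamma|\asymp|\zeta^t|$ and $|\gamma'|\asymp|v^t|$. Here ``flat'' and ``negligible'' mean the same. So Theorem \ref{thm:osc} applies with $A=A_2^{-1}$. It shows that each sequence $h_t$ is negligible, or eventually has constant sign and is at least a power of $1/t$ in absolute value.

Consequently the quotients of these sequences, taken modulo negligible ones, form an ordered field. It is closed under $\Delta$, since $h\circ T$ is smooth. Each element is thus eventually monotone up to a negligible error, and has a limit in $[-\infty,\infty]$.

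Suppose that neither $h_t$ nor $\Delta h_t$ is negligible, and put $m_t=h_t/\Delta h_t$. Then $\Delta m_t$ has a limit, hence so does $m_t/t$. As $m_t$ has constant sign, $t\,\Delta h_t/h_t$ has a limit too. This limit is finite and nonpositive, because $|h_t|$ lies between a power of $1/t$ and a constant. If only $\Delta h_t$ is negligible, the limit is $0$. In all cases $\Delta h_t=O(|h_t|/t)$ up to a negligible term, and iterating gives the last claim.
\end{proof}

Apply the lemma to $\log q_j$. Call $j$ \emph{deep} if $|\log q_j|=t^{-\beta_j+o(1)}$ with $\beta_j<1$, and \emph{shallow} otherwise. Recall that $\log x_j^{t+1}=\log x_j^t+\log q_j$ and $x_j\le1$. So there is $\kappa>0$ such that, for each $\delta>0$ and all large $t$,
\begin{equation}\label{eq:deep}
\begin{aligned}
&q_j<1\ \text{ and }\ x_j^t\le e^{-t^\kappa}&&\text{for deep }j,\\
&|\log q_j|\le t^{-1+\delta}\ \text{ and }\ x_j^t\ge e^{-t^\delta}&&\text{for shallow }j.
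\end{aligned}
\end{equation}
Applying the lemma to $|v|^2$ and using $\sum|v^t|<\infty$, we get $|v^t|\le t^{-1+\delta}$. Applying it to $\lambda^2$, we get $\lambda_t=t^{-\beta+o(1)}$, where $\beta=\infty$ stands for negligible. Moreover $\beta>0$, because $H(x^*)=0$ and $|y^t-y^*|=O(t^{-\alpha})$.

To prove that a set of initial conditions is null, we may split it into countably many pieces. So we may fix the set of deep coordinates, rational bounds for the exponents, all the constants, the time from which the estimates hold, and a bound on the logarithmic coordinates of $x^0$. In each proof below, $E$ denotes the compact set of initial conditions satisfying the resulting inequalities. At time $m$ its logarithmic coordinates are $O(m)$.

\begin{lemma}[A slowly decaying Hessian is unstable]\label{lem:cone}
The initial conditions of slow orbits with $\beta<1$ form a null set.
\end{lemma}

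\begin{proof}
Fix rationals $\bar\beta\in(0,1)$ and $\delta<\min(\bar\beta,1-\bar\beta)/5$ with $t^{-\bar\beta-\delta}\le\lambda_t\le t^{-\bar\beta+\delta}$. Take $m$ large and consider the window $m\le t\le m+L$, where $L=\lceil m^{1-\delta}\rceil$. By Lemma \ref{lem:tame}, $\|\Delta H_t\|=O(\lambda_t/t)$. So $H_t=H_m+o(\lambda_m)$ on the window.

Fix $k\ge2/\delta$. By Newton's interpolation formula and $\Delta^ky^t=O(t^{-k})$,
\[
y^{m+s}=\sum_{i<k}\binom si\Delta^iy^m+O(m^{-2}),\qquad0\le s\le L.
\]
Rounding the vectors $\Delta^iy^m$ therefore splits $T^mE$ into $m^{O(1)}$ classes, such that two orbits of one class stay within $O(m^{-2})$ of each other on the window.

Fix a class and a point $\bar y$ in it. Let $\bar\lambda=\lambda(\bar y)$, and let $S$ be $\cE H(\bar y)$ with the deep rows and columns replaced by zero. These entries were negligible. Use the inner product in which $S$ is self-adjoint, given by $\cE(\bar y)^{-1}$. By Lemma \ref{lem:jac}(b) and \eqref{eq:deep}, the difference $d_t$ of two orbits of the class satisfies
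\[
d_{t+1}=(Q_t+S)d_t+o(\bar\lambda)|d_t| .
\]
Here $Q_t$ is diagonal, with entries $1$ on the shallow coordinates and in $(0,1]$ on the deep ones.

The largest eigenvalue of $S$ is at least $c\bar\lambda$, so its spectrum has a gap $(\vartheta,\vartheta+c'\bar\lambda)$ with $\vartheta\ge0$ and some eigenvalue above it. Split $d=d^++d^-$ according to this gap. The deep coordinates belong to $d^-$. Then
\[
|d^+_{t+1}|\ge(1+\vartheta+c'\bar\lambda)|d_t^+|-o(\bar\lambda)|d_t|,\qquad
|d^-_{t+1}|\le(1+\vartheta)|d_t^-|+o(\bar\lambda)|d_t| .
\]
So the cone $|d^-|\le|d^+|$ is invariant, and inside it $|d^+|$ grows by a factor of at least $1+c'\bar\lambda/2$ per step. Hence if $d_m$ lies in the cone, then $|d_m|\le\sigma_m:=\exp(-cm^{1-\bar\beta-2\delta})$.

A top eigenvector of $S$ is supported on the shallow coordinates, and is tangent to $\cS$ at $\bar y$ up to a negligible error. Fix the values of the deep coordinates. The shallow ones then lie on a product of spheres, which we parametrize near $\bar y$ by orthogonal projection to its tangent space. Each line parallel to the projected eigenvector meets the class in a set of diameter $O(\sigma_m)$. The density of $\mu$ in the shallow coordinates is at most $e^{O(m^\delta)}$, and the deep logarithmic coordinates are $O(m)$. By Fubini's theorem, $\mu(T^mE)\le e^{O(m^\delta)}\sigma_m$.

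By Lemma \ref{lem:jac}(c), the Jacobian of $T^m$ on $E$ is at least $\exp(-O(m^\delta+m^{1-2\bar\beta+2\delta}))$. Our choice of $\delta$ gives $1-\bar\beta-2\delta>\max(\delta,1-2\bar\beta+2\delta)$. Letting $m\to\infty$, we get $\mu(E)=0$.
\end{proof}

\begin{lemma}[A quickly decaying Hessian preserves volume]\label{lem:volume}
The initial conditions of slow orbits with $\beta\ge1$ form a null set.
\end{lemma}

\begin{proof}
Fix $\kappa$ and an integer $K$ with $|v^t|\ge t^{-K}$. Put $J=2K+n+3$, and fix $\delta<\min(\kappa/2,1/n)/J$. We have $\lambda_t\le t^{-1+\delta}$, and we may assume that $\sum_t|v^t|\le C$ on $E$. Let $\mu_0$ be the analogue of $\mu$ on the face spanned by the shallow strategies.

Take $m$ large. Obtain $\hat y^m$ from $y^m$ by deleting the deep coordinates and renormalizing. Let $\hat y^t=T^{t-m}\hat y^m$ be its orbit, which lies in that face. By Lemma \ref{lem:jac}(b) and \eqref{eq:deep}, $\|DT(y^t)\|\le1+O(t^{-1+\delta})$. Initially $|\hat y^m-y^m|=O(e^{-m^\kappa/2})$. Since $J\delta<\kappa/2$, induction gives
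\[
|\hat y^t-y^t|\le e^{-m^\kappa/3}\qquad\text{for }m\le t\le m^J .
\]
This has three consequences.
\begin{itemize}
\item For these $t$, the logarithmic coordinates of $\hat y^t$ in the face are $O(m^{J\delta})$. So all the $\hat y^t$ lie in one box of $\mu_0$-measure $O(m)$.
\item The sum of $\lambda^2+|v|$ along $\hat y^m,\dots,\hat y^{m^J}$ is bounded. So the Jacobian of $T^{t-m}$ at $\hat y^m$, with respect to $\mu_0$, is bounded below by a constant.
\item The first step increases $P$ by at least $cm^{-2K}$.
\end{itemize}

Let $\hat E$ be the set of all the points $\hat y^m$. Split it into $O(m^{2K})$ pieces according to the value of $P$, using half-open intervals of length $cm^{-2K}$. After one step, a point has left the interval of its piece for good. Since $T$ is injective, the forward images of a piece are pairwise disjoint. The first $m^J-m$ of them fit in the box, so each piece has measure $O(m^{1-J})$. Hence $\mu_0(\hat E)=O(m^{2K+1-J})$.

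The deep logarithmic coordinates at time $m$ are $O(m)$, so $\mu(T^mE)=O(m^{2K+1-J+n})\to0$. The Jacobian of $T^m$ on $E$ is bounded below by a constant, again by Lemma \ref{lem:jac}(c). So $\mu(E)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemmas \ref{lem:conv}, \ref{lem:strict}, \ref{lem:cone} and \ref{lem:volume}, almost every orbit converges exponentially fast to a KKT point $x^*$ with $H(x^*)=0$. Consider such an orbit. If $e_j(x^*)=0$, then $\log q_j$ tends to zero exponentially fast. So $\log x_j^t$ converges and $x_j^*>0$. Therefore $e_j(x^*)<0$ whenever $x_j^*=0$.

It remains to discard the orbits for which $P$ is not constant on the smallest face containing $x^*$. Fix that face, a compact subset of its relative interior containing $x^*$, and the constants in the exponential bounds. On the relative interior of the face, $|v|^2$ is a nonzero analytic function. The projection of $x^m$ to the face lies in a fixed compact subset of the relative interior and satisfies $|v|\le Ce^{-cm}$. The set of such points has measure $O(e^{-c'm})$. The other logarithmic coordinates are $O(m)$, so $\mu(T^mE)\to0$. The Jacobian of $T^m$ on $E$ is bounded below, since $\lambda_t$ and $|v^t|$ decay exponentially. So $\mu(E)=0$. \qed

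\subsection{On the speed of convergence}

The rate in Theorem \ref{thm:main} is asymptotic, and we give no bound on the time before it sets in. One should not expect a good bound. MWU can need exponentially many steps to reach an approximate equilibrium of a potential game \cite{APPS}. Computing an equilibrium is CLS-complete already in network coordination games \cite{APY}. The theorem shows that these difficulties are transient: from almost every start, degeneracy does not slow down the final approach.

\section{Applications}

\begin{proof}[Proof of Corollary \ref{cor:games}]
Let $P$ be the expected potential, which is multilinear. The utility of player $i$ differs from $P$ by a term that does not depend on her own strategy, and this term cancels in the exponential rule. So Theorem \ref{thm:main} applies. Since $P$ is constant on the face spanned by the support of the limit, all pure profiles in that face have the same potential. If some player mixes, then two of these profiles differ only in her strategy, so she is indifferent between them. Without such ties, the limit is pure. It is strict because $e_{ij}<0$ for all unused strategies.
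\end{proof}

The corollary covers every congestion game, including those with identical resources or symmetric players. For the example $P=\prod_i(x_{i1}-\frac12)$ of the introduction, it shows that MWU almost always reaches a global maximum, although the center is a second order stationary point.

With the linear rule and multilinear $P$, the dynamics \eqref{eq:mwu} is the model of weak selection in a haploid population studied in \cite{MPP}. Players are loci, strategies are alleles, and $P$ is the mean fitness. That paper shows, for two loci, that selection almost always eliminates genetic diversity. Theorem \ref{thm:main} gives the same conclusion for any number of loci and sufficiently weak selection, assuming only that substituting one allele always changes the fitness.

\appendix
\section{Stable manifold theorem}

\begin{theorem}[{\cite[Theorem III.7]{Shub}}]\label{thm:manifold}
Let $y^*$ be a fixed point of a $C^1$ local diffeomorphism $T$, and suppose that $DT(y^*)$ has an eigenvalue of modulus greater than one. Then there are a neighborhood $U$ of $y^*$ and a $C^1$ disk of positive codimension containing every point whose forward orbit stays in $U$.
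\end{theorem}

\section{Preliminaries on Semialgebraic and Analytic Functions}\label{app:facts}

We use the following facts on semialgebraic sets \cite{BCR,vdD}.
\begin{itemize}
\item Sets defined by first order formulas over $\R$ are semialgebraic. Every semialgebraic family of nonempty sets has a semialgebraic section.
\item Finitely many semialgebraic sets and functions admit a cylindrical decomposition into finitely many smooth cells on which the functions are smooth. The degrees and the number of cells in these constructions are bounded independently of the real coefficients.
\item A semialgebraic function of $(b,s)$ that is continuous in $s$ is jointly continuous for $b$ outside a nowhere dense semialgebraic set.
\item We have $\dim(\overline Z\setminus Z)<\dim Z$. A set of dimension $k$ is a finite union of a set of lower dimension and of smooth graphs with bounded derivative over open subsets of coordinate $k$-planes. (Split according to the largest Pl\"ucker coordinate of the tangent space.)
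\item (\L ojasiewicz inequality.) If $h_1,h_2$ are continuous and semialgebraic on a compact semialgebraic set, and $h_2$ vanishes wherever $h_1$ does, then $|h_2|^N\le C|h_1|$ for some $N$.
\end{itemize}
We also use these facts from analysis.
\begin{itemize}
\item If $f$ is analytic on a compact analytic manifold and $c\in\R$, then $|f-c|^\vartheta\le C|\nabla f|$ for some $\vartheta<1$ wherever $|f-c|$ is small enough \cite{Loj}.
\item If $h\not\equiv0$ is analytic on a connected open set, then within any compact subset the set $\{|h|\le\varepsilon\}$ has measure $O(\varepsilon^c)$ for some $c>0$. This follows from Weierstrass preparation.
\item A formal map $T$ tangent to the identity is the time-one map of the formal vector field given by the logarithm of the operator $\phi\mapsto\phi\circ T$ \cite[Section 3]{IY}. Every formal power series is the Taylor series of a smooth function (Borel).
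\item Let a continuous function on a compact interval map null sets to null sets. If the negative part of its derivative is integrable over the set where the derivative exists, then the function is absolutely continuous \cite[Chapter IX, Section 7]{Saks}.
\end{itemize}

\end{document}
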